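# Doubly periodic Scherk surfaces of every genus and every angle, and their helicoidal limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge1$ and every $\theta\in(0,\pi)$ we construct a properly embedded doubly periodic minimal surface whose quotient has genus $g$ and four Scherk ends, with angle $\theta$ between the top and bottom ends. For fixed $g$ these surfaces form a path-connected family. As $\theta\to0$ they subconverge, after rescaling, to a translation-invariant helicoid with exactly $g$ handles per period.

## 1. Introduction

### Previous results

The known results on embedded doubly periodic minimal surfaces with four non-parallel ends are as follows.

- **Genus 0.** Scherk's surfaces exist for every angle and are the only examples (Lazard-Holly–Meeks [LM]).
- **Genus 1.** Karcher [K] found an example with orthogonal ends. Baginski–Ramos Batista [BR] and Douglas [D] sheared it. The limit of their family is the singly periodic genus-one helicoid of Hoffman–Karcher–Wei [HKW].
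- **Genus $g\ge2$.** Weber and Wolf [WW] constructed examples with *orthogonal* ends. They proposed shearing these to reach a translation-invariant genus-$g$ helicoid.

Connor [C] gives numerical evidence for further orthogonal examples. The deformation theory of Hauswirth–Traizet [HT] is local and assumes nondegeneracy.

For helicoids of arbitrary genus, Traizet–Weber [TW] constructed screw-motion invariant examples near a degenerate limit. Hoffman–Traizet–White [HTW] constructed periodic examples in $\mathbb S^2\times\mathbb R$ and nonperiodic examples in $\mathbb R^3$. They remark that the periodic examples also have limits in $\mathbb R^3$, but their exact-genus theorem is stated for the nonperiodic case.

### The new result

Identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$, with coordinates $(x+iy,z)$. Put
$$v_\pm=2\pi e^{\pm i\theta/2},\qquad \Lambda_\theta=\mathbb Zv_++\mathbb Zv_- .$$

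**Theorem.** *For every $g\ge1$ there are a path-connected family $\mathcal C$ of properly embedded doubly periodic minimal surfaces in $\mathbb R^3$ and a continuous, proper, **surjective** map $\theta:\mathcal C\to(0,\pi)$ with the following properties.*

1. *The translation group of $M\in\mathcal C$ is $\Lambda_\theta$. The quotient $M/\Lambda_\theta$ has genus $g$ and four vertical Scherk ends. The two top ends are parallel to $v_+$ and the two bottom ends to $v_-$.*
2. *$\mathcal C$ contains a surface with $\theta=\pi/2$ having the symmetries and Weierstrass divisors of [WW].*
3. *If $M_n\in\mathcal C$ and $\theta_n=\theta(M_n)\to0$, then a subsequence of $\theta_n^{-1}M_n$ converges smoothly, with multiplicity one, to a properly embedded minimal surface invariant under translation by $(0,2\pi,0)$. Its quotient has genus exactly $g$ and two ends, asymptotic to those of the helicoid $x\sin y+z\cos y=0$.*

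This carries out the program of Weber and Wolf in every genus. To my knowledge, for $g\ge2$ both the existence for $\theta\ne\pi/2$ and assertion 3 are new. The proof does not use the existence theorem of [WW]. No uniqueness is claimed.

We solve the period problem by a degree argument. The degree is computed at $\theta=\pi/2$ by deforming the period equations to a system solved by Legendre polynomials. Embeddedness then supplies the compactness needed to vary $\theta$.

Two ideas come from [HTW]: counting modulo 2 surfaces whose handles lie on a rotation axis, and using a force to stop handles from escaping. Solving a limiting system through a differential equation for a polynomial is in the spirit of [TW, CW].

### Standard facts

**(F1)** A complete minimal immersion of finite total curvature in $\mathbb R^3$ is proper. If it is embedded, its ends are graphs of at most logarithmic growth over a common plane [JM, S].

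**(F2)** Suppose a proper minimal immersion of a connected surface is, away from finitely many points, a locally smooth limit of embeddings. Then it is a finite covering of an embedded surface. Indeed, two minimal sheets that meet without coinciding cross transversally along some arc, and such a crossing would persist in the approximating embeddings.

**(F3)** Two disjoint Scherk ends are not asymptotic to the same flat half-cylinder. Otherwise their difference would be a positive, exponentially decaying solution of a uniformly elliptic equation in divergence form. Its flux would be zero at infinity but nonzero through a small regular level set.

**(F4)** Real analytic sets are locally path connected [L].

In limit arguments we pass to subsequences freely and often omit the index $n$. We write $A\asymp B$ if $A/B$ stays between positive constants.

## 2. The Weierstrass data

Fix $g\ge1$. Let $Z=\mathbb C/2\pi i\mathbb Z$, with coordinate $\zeta=z+it$. Adding the points $z=\pm\infty$ makes $Z$ a sphere. Given $\zeta_j=z_j+it_j\in\mathbb C$ for $1\le j\le g$, set
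$$\zeta_0=0,\qquad \zeta_{-j}=-\overline{\zeta_j},\qquad e_j=(-1)^{g-j}\quad(|j|\le g).$$
Let $\mathcal P\subset\mathbb C^g\times(0,\pi)$ be the convex open set of $(\zeta_1,\dots,\zeta_g,\theta)$ with
$$0<z_1<\dots<z_g,\qquad \tau:=2\theta+\sum_{|j|\le g}e_jt_j\in(0,2\pi).$$
The $t_j$ are real numbers, not reduced modulo $2\pi$. Define
$$R(\zeta)=\frac{\prod_{|j|\le g}\sinh^{e_j}\frac{\zeta-\zeta_j}2}{\sinh\frac{\zeta-i\tau}2}
=e^{i\theta}\prod_{l=0}^g\frac{1-e^{a_l-\zeta}}{1-e^{b_l-\zeta}},\tag{1}$$
where $a_l$ and $b_l$ list the zeros and poles. Then $R(\pm\infty)=e^{\pm i\theta}$ and $R(-\bar\zeta)=\overline{R(\zeta)}$.

Let $\Sigma\to Z$ be the double cover defined by $G^2=R$, and let $\iota$ be its deck involution. The surface $\Sigma$ has genus $g$ and four punctures. Its branch points are $P_j$ over $\zeta_j$ and $V$ over $i\tau$. We also call their images in $Z$ branch points.

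With $U=\log G=u+i\varphi$, consider the Weierstrass representation
$$dx=\operatorname{Im}(\cosh U\,d\zeta),\qquad dy=-\operatorname{Re}(\sinh U\,d\zeta),\qquad z=\operatorname{Re}\zeta .\tag{2}$$
For $H=x+iy$ this reads
$$dH=\tfrac i2\big(\overline{G^{-1}d\zeta}-G\,d\zeta\big)=e^{i\varphi}(\cosh u\,dt-i\sinh u\,dz).\tag{3}$$
The induced metric $\cosh u\,|d\zeta|$ is regular and complete on $\Sigma$.

Define the real analytic *period map* $\Pi:\mathcal P\to\mathbb C^g$ by
$$\Pi_j=\int_{[\zeta_{j-1},\zeta_j]}dH,\qquad 1\le j\le g.$$
Here we integrate over straight segments, using branches of $G$ that depend continuously on the parameters. The points of $\mathcal S=\Pi^{-1}(0)$ are called *solutions*.

We also use the rotated coordinates $\tilde x+i\tilde y=e^{-i\theta/2}H$. They satisfy (2) and (3) with $U$ replaced by $\tilde U=U-i\theta/2$.

**Lemma 1.** *Every solution has the following properties.*

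(a) *Formula (2) defines a proper minimal immersion $X:\Sigma\to\mathbb R^3/\Lambda_\theta$ with $X(P_j)=(0,0,z_j)$. It has two top Scherk ends with periods $\pm v_+$ and two bottom ones with periods $\pm v_-$. The maps $\iota$ and $(\zeta,G)\mapsto(-\bar\zeta,\bar G)$ act as half-turns about the $z$-axis and the $x$-axis.*

(b) *The points $0$ and $i\tau$ divide the circle $z=0$ into two arcs. On each sheet, one maps to a segment of length $a=2\pi\cos\frac\theta2$ parallel to the $x$-axis. The other maps to a segment of length $b=2\pi\sin\frac\theta2$ parallel to the $y$-axis. Thus $H(V)\equiv(v_++v_-)/2$ modulo $\Lambda_\theta$, and*
$$\int_0^{2\pi}(\cosh u(it)-1)\,dt\le\pi\theta.\tag{4}$$

(c) *On $\Sigma^+=\{z>0\}$, the function $\tilde x$ is defined modulo $2\pi$ and $\tilde y$ is single valued. Both vanish at $P_1,\dots,P_g$, and $|\tilde y|\le\pi\theta$. If $d(\zeta)$ is the distance in $Z$ to the branch points, then*
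$$|\sinh\tilde U|\le \frac{C\theta}{\min(d,z)}\qquad(z>0).\tag{5}$$

*Proof.* (a) By symmetry, $dH$ has zero integral over all $2g$ segments $[\zeta_{j-1},\zeta_j]$ with $-g<j\le g$. The cycles over these segments, together with loops around the punctures, generate $H_1(\Sigma)$. The remaining statements follow from (3).

(b) On $z=0$ the function $R$ is real, and it changes sign at $0$ and $i\tau$. By (3), the two arcs map monotonically to segments in the stated directions.

Slit the upper half-cylinder along the polygon $\zeta_0\zeta_1\cdots\zeta_g$, and take the branch with $G(+\infty)=e^{i\theta/2}$. The slit contributes nothing to Stokes' formula, so the two segments add up to $v_+=a+ib$. This determines their lengths. The left side of (4) equals $a+b-2\pi\le\pi\theta$.

(c) The group $H_1(\Sigma^+)$ is generated by the cycles over the upper segments and the loops around the top ends. So $H$ is defined on $\Sigma^+$ modulo $\mathbb Zv_+$.

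By (b), its boundary values lie, up to sign, on the legs of a right triangle with hypotenuse $[0,v_+]$ and altitude $\pi\sin\theta$. The harmonic function $\tilde y$ extends over the top punctures, so the maximum principle gives $|\tilde y|\le\pi\sin\theta$. Since $|\nabla\tilde y|=|\sinh\tilde U|$ in the coordinate $\zeta$, inequality (5) is the interior gradient estimate. ∎

Note that $\sinh\tilde U$ is small exactly when $R$ is close to $e^{i\theta}$. We call a solution *embedded* if $X$ is injective.

## 3. Real solutions

Call a point of $\mathcal P$ *real* if $\theta=\pi/2$ and all $t_j=0$. The real points form the cone $\Delta=\{0<z_1<\dots<z_g\}$. At such a point $R=ir$, where
$$r=\frac{\prod_j\sinh^{e_j}\frac{\zeta-z_j}2}{\cosh\frac\zeta2}
=\frac{\prod_j(1-e^{z_j-\zeta})^{e_j}}{1+e^{-\zeta}}.\tag{6}$$

In the variable $\omega=\tanh(\zeta/2)$, the function $r$ is a positive multiple of $\prod_j(\omega-\omega_j)^{e_j}$, where $\omega_j=\tanh(z_j/2)$. It equals $\pm1$ at $\omega=\pm1$.

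Its zeros and poles interlace. Hence $r$ maps the upper $\omega$-half-plane, which is the strip $0<t<\pi$, into the upper half-plane. In particular, it increases between its poles on the real $\omega$-axis.

**Proposition 2.** *Every real solution is embedded.*

*Proof.* In the coordinates $(\tilde x,\tilde y)$ the lattice is $(2\pi\mathbb Z)^2$. On the strip $Q=\{0\le t\le\pi\}$ take the branch with $0\le\operatorname{Im}\tilde U\le\pi/2$. By (3), both $\tilde x$ and $\tilde y$ increase strictly with $t$. So $(\tilde x,\tilde y,z)$ is injective on $Q$.

Consider the edge $t=0$. On an interval where $r>0$ we have $\tilde x=0$ and $\tilde y_z=-\sinh u$, with $u$ increasing. On a bounded interval $\tilde y$ vanishes at both ends, so it is positive inside. On $(z_g,\infty)$ it is positive because $r<1$. In the same way, $\tilde y=0$ and $\tilde x>0$ where $r<0$.

Now consider the edge $t=\pi$. Lemma 1(b) gives $(\tilde x,\tilde y)=(\pi,\pi)$ at $V$. For $z>0$ we have $r>1$, so $\tilde x=\pi$ and $\tilde y<\pi$. For $z<0$ we have $r<-1$, so $\tilde y=\pi$ and $\tilde x<\pi$.

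Thus $Q$ embeds in $[0,\pi]^2\times\mathbb R$. This box is a fundamental domain for the reflections $\tilde x\mapsto-\tilde x$ and $\tilde y\mapsto-\tilde y$ of $\mathbb R^3/\Lambda_{\pi/2}$. These reflections are induced by the two lifts of $\zeta\mapsto\bar\zeta$, for which $Q$ is a fundamental domain in $\Sigma$.

By the inequalities above, a point of $Q$ maps into a wall exactly when it is fixed by the corresponding reflection of $\Sigma$. Hence $X$ is injective. ∎

For $I_j=(z_{j-1},z_j)$ and $\frac12\le s<1$, put
$$A_j=(1-s)\int_{I_j}|r|^s\,dz,\qquad B_j=(1-s)\int_{I_j}|r|^{-s}\,dz,\qquad F^s=(A_j-B_j)_{j=1}^g .$$
On $\Delta$, formula (3) shows that $\Pi_j$ is a constant unimodular multiple of $F_j^{1/2}$.

Each $I_j$ joins a zero and a pole of $r$. The map $F^s$ extends continuously to $s=1$, where $A_j=|\operatorname{Res}r\,d\zeta|$ at the pole and $B_j=|\operatorname{Res}r^{-1}d\zeta|$ at the zero. Since $|r|$ is even, $F^s=0$ implies $A_j=B_j$ for all $-g<j\le g$.

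**Proposition 3.** *The map $F^{1/2}:\Delta\to\mathbb R^g$ has compact zero set and degree $\pm1$ at $0$.*

*Proof.* We show that $F^1$ has a single zero, which is nondegenerate, and that the zeros of the homotopy form a compact subset of $\Delta\times[\frac12,1]$.

**Step 1: the case $s=1$.** Let $\nu=g+1$. Write $r=p(\omega)/q(\omega)$ with $\deg p=\nu$, $\deg q=\nu-1$ and $p(1)=q(1)=1$. Then $p(-1)=-q(-1)\ne0$.

The equation $F^1=0$ says that there is a constant $m$ such that
$$p\ \text{ divides }\ (1-\omega^2)p'-mq,\qquad q\ \text{ divides }\ (1-\omega^2)q'+mp.$$
Both quotients have degree at most one, and the first has leading coefficient $-\nu$. Evaluating at $\omega=\pm1$ gives $m=\nu$ and
$$(1-\omega^2)p'=\nu(q-\omega p),\qquad (1-\omega^2)q'=\nu(\omega q-p).\tag{7}$$
Hence $((1-\omega^2)p')'+\nu(\nu+1)p=0$. So $p$ and $q$ are the Legendre polynomials of degrees $\nu$ and $\nu-1$. Conversely, these polynomials satisfy (7), and their roots are symmetric and interlace in $(-1,1)$. Thus $F^1$ has exactly one zero.

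Because the roots are simple, this derivation also holds to first order along any vector in $\ker dF^1$. The corresponding variations $\dot p,\dot q$ therefore satisfy (7). So $\dot p$ is a polynomial solution of Legendre's equation with $\dot p(1)=0$. This gives $\dot p=\dot q=0$, and the zero is nondegenerate.

**Step 2: clusters.** Take a sequence of zeros of $F^{s_n}$ with $s_n$ convergent. By Step 1 we may assume $s_n<1$. Call $z_{-g},\dots,z_g$ the *nodes*.

A *window* is a sequence of coordinates $\xi=(z-c)/\delta$, with $\delta\equiv1$ or $\delta\to0$, in which each node converges or tends to infinity. Nodes with a common finite limit form a *cluster*. The *charge* $\sum e_k$ of a cluster is $0$ or $\pm1$, since the signs alternate.

Write $|r|=K\rho$, with constants $K=K_n>0$ chosen so that $\rho=\rho_n$ converges to a positive function $\rho_\infty$ away from the clusters. Near a cluster, $\rho$ is $\prod|\xi-\xi_k|^{e_k}$ times a function with a positive uniform limit. We prove four claims.

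*(i) At a cluster of charge $0$ located at $\xi_0$, we have $K\rho_\infty(\xi_0)\to1$.*

Let $\Phi=\prod(\xi-\xi_k)^{e_k}$, the product being over the cluster. Integrating the principal powers $\Phi^{\pm s}$ around infinity gives
$$\int_{\{\Phi<0\}}|\Phi|^s\,d\xi=\frac{\pi s}{\sin\pi s}\Big|\sum e_k\xi_k\Big|=\int_{\{\Phi<0\}}|\Phi|^{-s}\,d\xi .$$
Summing $A_j=B_j$ over the intervals where $\Phi<0$ now proves the claim.

*(ii) If $I_j$ joins consecutive clusters, then $A_j\le C\delta K^s$ and $B_j\le C\delta K^{-s}$. If its pole is alone in its cluster, then $A_j\asymp\delta K^s$. If its zero is alone, then $B_j\asymp\delta K^{-s}$.*

Alternation of the signs gives $\rho\le C/|\xi-\text{pole}|$ and $1/\rho\le C/|\xi-\text{zero}|$ on $I_j$. The reverse bounds hold near an isolated node. The claim follows from $(1-s)\int_0^1\xi^{-s}d\xi=1$.

*(iii) In a window with at least two clusters, $K\asymp1$. In any window, a cluster of charge $\pm1$ with more than one node forces $K^{\pm1}\to\infty$.*

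Rescale such a cluster by its diameter $\eta\to0$. The new window has at least two clusters, and its constant is $\asymp K\eta^{\pm1}$. So the second assertion follows from the first, applied to the new window.

We prove the first by induction on the number of nodes with finite limit. Suppose $K\to\infty$. By (i) no cluster has charge $0$. By induction every cluster of charge $-1$ is a single node. Consecutive clusters have opposite charges, so (ii) gives $A_j/B_j\to\infty$ on the interval between them. This is a contradiction. The case $K\to0$ is symmetric.

*(iv) If $K\asymp1$ and an odd number of nodes have finite limits, then every cluster is a single node.*

Some cluster has nonzero charge, and by (iii) all such clusters are single nodes. So it suffices to exclude an interval $I_j$ joining a single node to a cluster of charge $0$.

Normalize $K=1$. Suppose the single node is a zero, the other case being symmetric. By (i), $\rho_\infty$ runs monotonically from $0$ to $1$ along the limit interval. If $\lim s_n<1$, dominated convergence contradicts $A_j=B_j$.

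If $s_n\to1$, use the bound $\rho\le C(1+\eta/|\xi-\text{pole}|)$, where $\eta\to0$ is the diameter of the cluster. It gives $A_j/\delta\le C(1-s+\eta^s)\to0$, while $B_j/\delta\asymp1$. This is again a contradiction.

Now suppose that $z_g$ is bounded. If $z_g\to0$, the window $\xi=z/z_g$ has $K\asymp z_g$, contrary to (iii). Otherwise (iii) and (iv), applied to $\xi=z$, show that the sequence subconverges in $\Delta$.

**Step 3: $z_g$ is bounded.** For $z\ge0$, let $\mu(z)$ be the length of $\{z'>z:r(z')<0\}$. By (6),
$$|r(z)|\asymp e^{\mu(z)}\prod_k\min(1,|z-z_k|)^{e_k}.\tag{8}$$
So a window with $\delta=1$ and center $c\ge0$ has $K\asymp e^{\mu(c)}$.

Suppose $\mu(0)\to\infty$. Let $I_j$ be the highest interval with $r<0$ whose length tends to infinity. On it, (8) gives $|r|^{-1}\le Ce^{z-z_j}/\min(1,z_j-z)$, so $B_j$ is bounded.

The unit window at the pole $z_{j-1}$ has $K\to\infty$. The cluster of this pole has charge $0$ or $-1$, so by (i) and (iii) it is a single node. Then $A_j\to\infty$, a contradiction. Hence $\mu(0)$ is bounded.

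Suppose now that $z_g\to\infty$. Let $I_j$, with $j\ge1$, be the lowest interval whose length $\ell$ tends to infinity. Then $r>0$ on $I_j$. By (iv), applied to $\xi=z$, the zero $z_{j-1}$ stays away from the other nodes.

Consider the half-cylinder above the middle circle $z=(z_{j-1}+z_j)/2$. There $r^s+r^{-s}$ is holomorphic off the intervals $\bar I_k$ on which $r\le0$. Its jump across each of them has integral zero, because $A_k=B_k$. So $\cosh(s\log r)$ has mean $1$ on the middle circle.

On that circle $\log r=S+O(e^{-\ell/2})$, where $S=\mu(z_j)$ is bounded. Therefore $S=O(e^{-\ell/4})$.

On $I_j$ write $r=r_-r_+$, where $r_+=\prod_{k\ge j}(1-e^{z_k-z})^{e_k}$. Alternation of the signs gives $0<r_-<1$. Also
$$0\le\log r_+(z)=\int_{\{z'>z_j,\ r(z')<0\}}\frac{dz'}{1-e^{z-z'}}\le S+\log\Big(1+\frac S{z_j-z}\Big).$$
We have
$$A_j-B_j=(1-s)\int_{I_j}r_-^s(r_+^s-r_+^{-s})\,dz-(1-s)\int_{I_j}r_+^{-s}(r_-^{-s}-r_-^s)\,dz.$$
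The first term is $O(S\ell+S^s\ell^{1-s})$, so it tends to zero. The second integrand is nonnegative, and near the isolated zero $z_{j-1}$ it is $\asymp(z-z_{j-1})^{-s}$. So the second term is bounded below by a positive constant. This contradicts $A_j=B_j$. ∎

## 4. Limits of embedded solutions

Throughout this section we consider a sequence of embedded solutions with $\theta_n\to\theta_\infty\in[0,\pi)$. Nonzero vectors of $\Lambda_{\theta_n}$ have length at least a fixed positive multiple of $\theta_n$.

We now use complex windows $\xi=(\zeta-c_n)/\delta_n$. The coordinate ranges over $Z$ if $\delta\equiv1$, and over $\mathbb C$ in the limit if $\delta\to0$. The finite limits of branch points are called *limit points*.

By (1), away from the limit points $R_n$ subconverges to $0$, to $\infty$, or to a nonzero rational function $R_\infty$ of $e^\xi$ or of $\xi$, respectively. In the last case we call the window *regular*. The differentials of $X_n/\delta_n$ then converge to those given by (2) with $G^2=R_\infty$ and height differential $d\xi$.

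**Lemma 4.** *If $\delta=o(\theta)$ and $R_\infty$ is nonconstant, then $R_\infty(\infty)\ne0,\infty$, and all zeros and poles of $R_\infty$ are simple.*

*Proof.* Take a component of the Riemann surface of $\sqrt{R_\infty}$ over $\mathbb C$. Remove the points over multiple zeros and poles. The limit metric on what remains is regular and complete, with finite total curvature.

The periods are finite limits of vectors in $\Lambda_{\theta_n}/\delta_n$, so they vanish. By (F1) and (F2), the limit covers an embedded surface of finite total curvature in $\mathbb R^3$.

If the lemma fails, some end has vertical limit normal. Then (F1) gives $|z|\le C\log(2+|X|)$ on the limit surface. But $z=\operatorname{Re}\xi+\text{const}$, while $|X|$ grows at most polynomially as $\xi\to\infty$. This is impossible. ∎

**Lemma 5.** *In a regular window with $\delta=O(\theta)$, suppose that both zeros and poles of $R_n$ converge to $\xi_0$. Then $R_\infty(\xi_0)\ne0,\infty$.*

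*Moreover, for each small $\varrho>0$ and all large $n$, the two points over $\xi_0+\varrho$ lie within intrinsic distance $C\varrho\delta$ of a branch point converging to $\xi_0$. The constant $C$ is independent of $\varrho$.*

*Proof.* Let $\lambda=R_\infty(\xi_0)$. Choose a Möbius map $T$ with $T(\lambda)=1$, taking $T(w)=w/\lambda$ if $\lambda\ne0,\infty$.

The functions $f_n=T\circ R_n$ do not converge uniformly near $\xi_0$. By the argument principle and the maximum principle, near $\xi_0$ we can write
$$f_n=h_n\prod_{l=1}^k\frac{\xi-\alpha_l}{\xi-\beta_l},\qquad 1\le k\le g+1,$$
where $\alpha_l,\beta_l\to\xi_0$ and $h_n\to T\circ R_\infty$ uniformly.

Rescale by the diameter $\eta$ of the set $\{\alpha_l,\beta_l\}$. The limit of $f_n$ is then a rational function with value $1$ at infinity. If it is constant, the points split into at least two groups, each with equally many zeros and poles. In that case repeat the procedure with one group. Since $k$ decreases, and $k=1$ gives a nonconstant limit, the process stops.

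We obtain a window of scale $o(\delta)$ in which $R_n$ has a nonconstant limit with value $\lambda$ at infinity. Lemma 4 gives $\lambda\ne0,\infty$. This proves the first assertion, and shows that the $\alpha_l,\beta_l$ are branch points.

For the second assertion, move straight from $\xi_0+\varrho$ towards $\alpha_1$, stopping at distance $2\eta$ from it. Along this segment $|R_n|\asymp1$, so its intrinsic length is at most $C\varrho\delta$. Continue through the successive windows, using fixed paths that avoid the limit points, followed by segments of the same kind. This adds length $o(\delta)$.

In the last window the limit function has a simple zero. By the first assertion no pole converges to it, so exactly one zero $\alpha_n$ does. Nearby, in that window's coordinate, $\cosh u\asymp|\xi-\alpha_n|^{-1/2}$. This is integrable along a ray, so we reach $\alpha_n$ with further length $o(\delta)$. ∎

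**Lemma 6.** *Let $\delta\asymp\theta$.*

(a) *The window is regular, and the zeros and poles of $R_\infty$ at finite points are simple.*

(b) *At each limit point, either exactly one branch point converges to it or Lemma 5 applies. In both cases, the points over any fixed non-limit point lie within distance $O(\delta)$ of a branch point converging to that limit point.*

(c) *If $\operatorname{Re}c_n/\delta_n\to+\infty$ and there is a limit point, then $\tilde y/\delta\to0$ locally uniformly away from the limit points.*

*Proof.* (a) Regularity follows from (5) and the symmetry of $R$. Suppose that $R_\infty$ has a multiple zero or pole at $\xi_0$.

If $\xi_0$ lies in the limit of the region $z>0$, then $\tilde y/\delta$ converges to a bounded harmonic function on a punctured neighborhood of each point over $\xi_0$. Its singularity is removable, yet $\sinh\tilde U_\infty\,d\xi$ has a pole there. This is a contradiction. The region $z<0$ is handled by symmetry.

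If $\xi_0$ lies on the limit of $z=0$, then $\cosh u_\infty$ is not integrable along that line near $\xi_0$. This contradicts (4) by Fatou's lemma.

(b) By (a), if several branch points have the same limit, they include both zeros and poles. A single branch point is reached as at the end of the preceding proof.

(c) The limit of $\tilde y/\delta$ is a bounded harmonic function on a finitely punctured compact surface, so it is locally constant. Hence $R_\infty$ is constant, and Lemma 5 applies at the limit point. Since $\tilde y$ vanishes at the branch points in $\Sigma^+$, letting $\varrho\to0$ shows that the constants are zero. ∎

**Proposition 7.** *Use the window $\xi=\zeta/\delta$ in either of the following cases.*

- **(A)** *$\theta_\infty>0$ and $\delta=1$. Put $\Lambda_\infty=\Lambda_{\theta_\infty}$.*
- **(B)** *$\theta_\infty=0$, $\delta=\theta$, and all branch points are within $O(\theta)$ of $0$ in $Z$. Put $\Lambda_\infty=\mathbb Z(0,2\pi,0)$.*

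*Then each limit point is the limit of exactly one branch point, and $X_n/\delta_n$ converges to a proper embedding $X_\infty$ into $\mathbb R^3/\Lambda_\infty$. In case (A) the limit has four Scherk ends. In case (B) it has two ends, asymptotic to those of $x\sin y+z\cos y=0$.*

*Proof.* In case (A), estimate (5) and symmetry give $R_\infty(\pm\infty)=e^{\pm i\theta_\infty}$.

In case (B), choose representatives $a_l,b_l=O(\theta)$ in (1). Evaluating at $-\infty$ gives $\sum(a_l-b_l)=-2i\theta$. Hence
$$R_\infty(\xi)=1+2i/\xi+O(\xi^{-2}).$$

In both cases $R_\infty$ is nonconstant, with simple zeros and poles. So the surface $G^2=R_\infty$ is connected, and its metric is regular over every finite point. By (4), the maps $X_n/\delta_n$ converge without any translation. The limit $X_\infty$ has periods in $\Lambda_\infty$.

The ends, described below, are proper and individually embedded. By (F2), $X_\infty$ covers an embedded surface. We check that the covering has degree one.

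In case (A) the ends are Scherk ends with periods $\pm v_+$ at the top and $\pm v_-$ at the bottom. If the degree exceeded one, the two top ends would have the same image. A large compact piece of the image would then have boundary class $v_++kv_-$ for some integer $k$. This class is nonzero in $H_1(\mathbb R^3/\Lambda_\infty;\mathbb Z/2)$, which is impossible.

In case (B), on the end where $G\to1$, formula (2) gives
$$z+ix=\xi+O(1),\qquad y=\arg\xi+y_0+o(1).$$
By Lemma 1(b), $y\in\pi\mathbb Z$ far out on the imaginary $\xi$-axis. So $y_0\equiv\pm\pi/2\pmod{2\pi}$. By the symmetry $\iota$, on the other end $y-\arg(z+ix)\to-y_0$. Thus the ends are disjoint and asymptotic to the two ends of the stated helicoid. The degree is again one.

Finally, suppose several branch points converge to $\xi_0$. By Lemmas 6(b) and 5, there are two distinct points over $\xi_0$, and their images are at distance at most $C\varrho$ for every small $\varrho$. This contradicts the injectivity of $X_\infty$. ∎

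## 5. Existence for every angle

**Lemma 8.** *Along a sequence of embedded solutions with $\theta_\infty\in(0,\pi)$, the height $z_g$ is bounded.*

*Proof.* Otherwise, let $j\ge1$ be the least index with $\ell=z_j-z_{j-1}\to\infty$. By (5), $R$ is close to $e^{i\theta}$ on the middle circle of the cylinder $z_{j-1}<z<z_j$. So the double cover is trivial over this cylinder. Take the sheet on which $\tilde U$ is small on the middle circle.

Since $\tilde y$ is bounded and harmonic, its Fourier expansion gives
$$\tilde y=\alpha_n+\beta_n(z-z_{j-1})+O(e^{z_{j-1}-z}+e^{z-z_j})$$
for $z_{j-1}+1\le z\le z_j-1$, with the same error for first derivatives. Here $\alpha_n=O(1)$ and $\beta_n=O(1/\ell)$.

On the middle circle, $\sinh\tilde U=-\beta_n+O(e^{-\ell/2})$. The period $\int\operatorname{Re}\cosh\tilde U\,dt$ of $\tilde x$ lies in $2\pi\mathbb Z$ and is close to $2\pi$, so it equals $2\pi$. Therefore
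$$\sqrt{1+\beta_n^2}=1+O(e^{-\ell/2}),$$
and $\beta_n\ell\to0$.

Lemma 6(c), in the unit window centered at $\zeta_j$, now gives $\alpha_n\to0$. So both top ends of the embedded limit in Proposition 7(A) are asymptotic to $\tilde y=0$. This contradicts (F3). ∎

**Proposition 9.** *The embedded solutions form an open and closed subset of $\mathcal S$. On each connected component $\mathcal C$ of this subset, $\theta:\mathcal C\to(0,\pi)$ is proper.*

*Proof.* Closedness follows from Proposition 7(A). For openness, (F3) shows that the ends of an embedded solution have distinct asymptotic half-cylinders. The ends and the remaining compact part vary continuously with the parameters, so nearby solutions are embedded.

For properness, take a sequence in $\mathcal C$ with $\theta_\infty\in(0,\pi)$. By Lemma 8 and Proposition 7, the branch points converge to $2g+2$ distinct points of $Z$, and the limit surface is embedded. In particular $\lim\tau\in(0,2\pi)$. Since $X(P_j)=(0,0,z_j)$, the limits of the $z_j$ are distinct.

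It remains to bound the real numbers $t_j-t_{j-1}$. Consider the strip $z_{j-1}<z<z_j$ in $\mathbb C$. On it take a primitive $H$ of (3) with $H(\zeta_{j-1})=H(\zeta_j)=0$.

Suppose first that $g-j$ is odd. Then an even number of branch points lie above the strip. Stokes' formula, as in Lemma 1(b), gives
$$H(\zeta+2\pi i)=H(\zeta)\pm v_+ .$$
Choose integers $m_n$ so that $\zeta_j-2\pi im_n-\zeta_{j-1}$ is bounded. Then $H(\zeta_j-2\pi im_n)=\mp m_nv_+$ is bounded. So $m_n$ is bounded, as required.

Suppose next that $g-j$ is even. Then $dH$ changes sign under $\zeta\mapsto\zeta+2\pi i$. The level circles just above $z_j$ have period $\pm v_+$, so
$$H(\zeta+2\pi i)=2w-H(\zeta),\qquad w=\pm v_+/2.$$

On an embedded solution, $H$ omits $w+\Lambda_\theta$. Indeed, a point with such a value has the same image as its $\iota$-conjugate, so it is a branch point. But at branch points $H\equiv0$ or $H\equiv(v_++v_-)/2$. Consequently, the winding numbers of the loop $H([\zeta_{j-1},\zeta_j])$ about $\pm v_+/2$ are constant on $\mathcal C$.

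A segment of length $4\pi$ on the middle line of the strip maps to a loop that is antipodally symmetric about $w$. Such a loop has odd winding number. Deform $[\zeta_{j-1},\zeta_j]$ within the strip into $m_n$ consecutive segments of this kind and two pieces of bounded length.

The images of the two bounded pieces subconverge to paths avoiding $w$, so they contribute a bounded amount to the winding number. Hence $m_n$ is bounded in this case too. ∎

### Proof of assertions 1 and 2

Consider the involution of $\mathcal P$ given by
$$\sigma(\zeta_1,\dots,\zeta_g,\theta)=(\bar\zeta_1,\dots,\bar\zeta_g,\pi-\theta).$$
It replaces $R(\zeta)$ by $-\overline{R(\bar\zeta)}$. So (3) gives $\Pi_j\circ\sigma=\pm i\,\overline{\Pi_j}$. After multiplying each $\Pi_j$ by a unimodular constant, we have
$$\Pi\circ\sigma=\overline\Pi,\qquad \Pi_j|_\Delta=\pm F_j^{1/2}.$$

By (F4), the components of $\mathcal S$ are path connected and open in $\mathcal S$. By Proposition 3, only finitely many of them meet $\Delta$, and one of them contributes an odd number to the degree of $F^{1/2}$. Call it $\mathcal C$.

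This component contains a real solution, so it is $\sigma$-invariant. By Propositions 2 and 9, it consists of embedded solutions and $\theta|_{\mathcal C}$ is proper.

Let $\mathcal O=\mathcal P\setminus(\mathcal S\setminus\mathcal C)$, an open set. By properness, the Brouwer degree of $\Pi$ at $0$ on the slice $\mathcal O\cap\{\theta=\text{const}\}$ is defined and independent of $\theta\in(0,\pi)$. We claim that it is odd.

On the slice $\theta=\pi/2$, the map $\Pi$ commutes with complex conjugation. Its Jacobian at a real point is therefore block diagonal. Make three small equivariant perturbations on a relatively compact invariant neighborhood of the zero set.

1. Add a real constant vector, so that the zeros of the restriction to $\Delta$ are nondegenerate. Their number is odd.
2. Add a small generic real multiple of $i(t_1,\dots,t_g)$, so that these zeros are nondegenerate for the full map.
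3. Perturb away from $\Delta$, where conjugation acts freely, so that all remaining zeros are nondegenerate.

The nonreal zeros occur in conjugate pairs, so the degree is odd. Hence $\theta(\mathcal C)=(0,\pi)$.

Identify each point of $\mathcal C$ with the lift $M\subset\mathbb R^3$ of its surface. Lemma 1 gives the genus and the ends. Modulo $\Lambda_\theta$, the point $P_g$ is the unique highest point with horizontal tangent plane. So every translation preserving $M$ lies in $\Lambda_\theta$.

Finally, the real solutions in $\mathcal C$ have the mirror symmetries found in Proposition 2, and their data (6) have the divisors of [WW]. ∎

## 6. The helicoidal limit

To prove assertion 3 we must show that no handle escapes.

**Proposition 10.** *Along a sequence of embedded solutions with $\varepsilon:=\theta\to0$, all branch points lie within $O(\varepsilon)$ of $0$ in $Z$.*

*Proof.* Group the branch points into clusters of diameter $O(\varepsilon)$ whose mutual distances are $\gg\varepsilon$. Call the cluster of $0$ the *core*. It contains $V$, because the short arc in Lemma 1(b) has $t$-length at most $b\le\pi\varepsilon$.

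Suppose that there are other clusters. We will estimate the total force on them in two incompatible ways.

**Step 1: the clusters lie near the real axis.** Take the window of scale $\varepsilon$ at any cluster. By (5) and symmetry, $R_\infty(\infty)=1$. So each cluster contains equally many zeros and poles, and we may pair them in (1) with $a_l-b_l=O(\varepsilon)$.

Remove from $Z$ a disc of radius $K\varepsilon$ about each cluster, with $K$ large and fixed. On the complement, (1) gives a single-valued branch of $\tilde U$ with $\tilde U(+\infty)=0$ and $|\tilde U|\le C\varepsilon/\min(d,1)$. We work on this sheet. Using (5) where $d\ge2\pi$, we obtain
$$|\tilde U|\le C\varepsilon/d\qquad(z\ge0).\tag{9}$$

It follows that
$$|\nabla(\tilde x-t)|=|\cosh\tilde U-1|\le C\varepsilon^2/d^2.$$
By (4), a point of $z=0$ on the boundary of the core disc is at intrinsic distance $O(\varepsilon)$ from $P_0$. Integrate from this point along straight segments, with detours around the discs. On such paths $\int d^{-2}|d\zeta|=O(1/\varepsilon)$. So $\tilde x\equiv t+O(\varepsilon)\pmod{2\pi}$. Rotating back, we find that outside the discs
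$$x\equiv t+O(\varepsilon)\pmod a\qquad(z\ge0,\ |t|\le\pi).\tag{10}$$

The function $x$ is defined modulo $a$ on all of $\Sigma$, and it vanishes at every $P_j$. By Lemma 6(b) and (10), each cluster therefore has $t=O(\varepsilon)$.

After enlarging $K$, we may center the discs at real points $0,\pm p_1,\dots,\pm p_m$, where
$$p:=p_1<\dots<p_m,\qquad p/\varepsilon\to\infty .$$
From now on $d$ denotes the distance to these centers. We do not assume that $p$ is bounded.

**Step 2: an expansion.** Put $f=\sinh\tilde U$ and $\kappa(w)=1/(e^w-1)$. Since $f(+\infty)=0$, Cauchy's formula on the cylinder reads
$$f(\zeta)=\sum_D\frac1{2\pi i}\oint_{\partial D}f(w)\,\kappa(\zeta-w)\,dw,$$
where the sum is over the discs. The numbers $c_D=\frac1{2\pi i}\oint_{\partial D}f\,dw$ are $O(\varepsilon)$. They satisfy three relations.

- At $p_k$, the number $c_k:=c_D$ is real, because $\tilde y$ is single valued on $\Sigma^+$.
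- At $-p_k$ it equals $-c_k+O(\varepsilon^2)$, because $\tilde U(-\bar\zeta)=\overline{\tilde U(\zeta)}-i\varepsilon$.
- At $0$ it equals $i\varepsilon+O(\varepsilon^2)$, because $\sum_Dc_D=-f(-\infty)=i\sin\varepsilon$.

Expand the kernel about the center of each disc. Writing $|w|$ for the distance to $0$ in $Z$, we have $|\kappa'(w)|\le C|w|^{-2}$ everywhere, and $|\kappa(w)|\le C|w|^{-2}$ for $\operatorname{Re}w\ge0$. So for $z\ge0$ and $d\ge2K\varepsilon$,
$$f=i\varepsilon\kappa+\psi+O(\varepsilon^2/d^2),\qquad
\psi(\zeta)=\sum_kc_k\big(\kappa(\zeta-p_k)-\kappa(\zeta+p_k)\big).\tag{11}$$

The function $\psi$ is real on both the real and the imaginary axis. Write $\langle\cdot\rangle_h$ for the mean over the circle $z=h$, and set
$$E=\langle\psi^2\rangle_0\ge0 .$$

**Step 3: an upper bound for $E$.** Let $h=p/2$. As in Lemma 8, the period of $\tilde x$ gives $\langle\operatorname{Re}\cosh\tilde U\rangle_h=1$. Also $\cosh\tilde U=1+f^2/2+O(|f|^4)$. By (9) and (11),
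$$\big|\operatorname{Re}\langle(i\varepsilon\kappa+\psi)^2\rangle_h\big|\le C\varepsilon^3\langle d^{-3}\rangle_h .$$

The left side equals $E$. Indeed, Cauchy's theorem gives $\langle\kappa^2\rangle_h=0$ and $\langle\psi^2\rangle_h=E$. The mean $\langle\kappa\psi\rangle_h$ is real, by the symmetry $t\mapsto-t$.

On this circle $d\asymp p+|t|$ for $|t|\le\pi$. Therefore
$$E\le\frac{C\varepsilon^3}{p^2(1+p)}.\tag{12}$$

**Step 4: a lower bound for $E$.** Introduce the Green functions of the half-cylinder and their weighted sum:
$$\Gamma_k(\zeta)=\log\left|\frac{\sinh\frac{\zeta+p_k}2}{\sinh\frac{\zeta-p_k}2}\right|,\qquad W=\sum_kc_k\Gamma_k .$$
Then $dW=-\operatorname{Re}(\psi\,d\zeta)$, and $W=0$ on $z=0$.

The point $\zeta=i\pi$ lies on the long segment of Lemma 1(b). By (4), its distance from $P_0$ along that segment is $\pi+O(\varepsilon)$. The segment makes angle $\varepsilon/2$ with $v_+$, so
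$$\tilde y(i\pi)=\pm\tfrac\pi2\varepsilon+O(\varepsilon^2).$$

Fix $N\ge2K$. Integrate $d\tilde y=-\operatorname{Re}(f\,d\zeta)$ from $i\pi$, using (11), along segments with detours that keep $d\ge N\varepsilon$. For $z\ge0$ and $d\ge N\varepsilon$ this gives
$$\tilde y=\pm\tfrac\pi2\varepsilon+\varepsilon\arg(1-e^{-\zeta})+W+O(\varepsilon/N)+o(\varepsilon).$$
The constant in $O(\varepsilon/N)$ is independent of $N$.

Consider the circles $|\zeta-p_k|=N\varepsilon$. On them $\tilde y=o(\varepsilon)$, by Lemma 6(c). Also $\arg(1-e^{-\zeta})=o(1)$ there, because $p_k/\varepsilon\to\infty$.

Fix $N$ large. Then on all these circles $W$ has the same sign and $|W|\ge\varepsilon$. Let $\widehat W=\pm W$, with the sign chosen so that $\widehat W$ is positive there.

Let $J$ be the maximum of $\Gamma_1$ on these circles. Since $e^{\Gamma_1}=|\cosh p+\sinh p\,\coth\frac{\zeta-p}2|$, we have
$$J\le p+\log(1+Cp/\varepsilon)\le C(1+p)\log(p/\varepsilon).$$

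The maximum principle gives $\widehat W\ge\varepsilon\Gamma_1/J$ on the half-cylinder outside the circles. Both sides vanish on $z=0$. Comparing their normal derivatives there gives
$$|\psi(it)|\ge\frac\varepsilon J\,\frac{\sinh p}{\cosh p-\cos t}.$$
The mean square of this Poisson kernel is $\coth p\ge(1+p)/(2p)$. Hence
$$E\ge\frac{\varepsilon^2}{C\,p\,(1+p)\log^2(p/\varepsilon)}.\tag{13}$$

Together, (12) and (13) give $p/\varepsilon\le C\log^2(p/\varepsilon)$. This contradicts $p/\varepsilon\to\infty$. ∎

### Proof of assertion 3

By Proposition 10, case (B) of Proposition 7 applies. In the coordinate $\xi=\zeta/\theta_n$, the $2g+2$ branch points converge to distinct points of $\mathbb C$. So the limit has genus exactly $g$. It is properly embedded in $\mathbb R^3/\mathbb Z(0,2\pi,0)$ and has the stated helicoidal ends.

It remains to see that no other part of $\theta_n^{-1}M_n$ contributes to the limit. The derivation of (10) applies equally when the core is the only cluster. By (10) and the symmetries, the part of $\theta_n^{-1}M_n$ lying over $|\zeta|\ge N\theta_n$ stays at distance at least $N-C$ from the $y$-axis.

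Thus, in any fixed compact subset of $\mathbb R^3$, only a bounded region of the $\xi$-plane contributes. The convergence is therefore smooth and has multiplicity one. ∎
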